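\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}

\title[Aharonov-Bohm operators below the Berezin exponent]{Sharp eigenvalue estimates for Aharonov-Bohm operators below the Berezin exponent}
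\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that eigenvalue moments of order $\gamma\geq 19/20$ of an Aharonov-Bohm operator, with any number of poles and in any planar open set of finite area, are bounded by their semi-classical values. We also prove a Li-Yau inequality with the sharp constant for the cubes of the eigenvalues. For one pole in a simply connected domain we reach every $\gamma>0$, above a threshold that is uniform in the domain and the flux.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Dirichlet realization of the Aharonov-Bohm operator
\begin{equation}\label{eq:ab}
H_\alpha^\Omega:=(\D-\alpha\A_0)^2\qquad\text{in } L_2(\Omega),
\end{equation}
where $\Omega\subset\R^2$ is open and of finite area, $\D:=-i\nabla$, $\A_0(x):=|x|^{-2}(-x_2,x_1)^T$ and $\alpha\in\R$. Its quadratic form has $C_0^\infty(\Omega\setminus\{0\})$ as a core. We ask for which $\gamma\geq0$ the operator $H=H_\alpha^\Omega$ satisfies
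\begin{equation}\label{eq:bly}
\tr(H-\Lambda)_-^\gamma\leq\frac1{4\pi(\gamma+1)}|\Omega|\Lambda^{\gamma+1},\qquad\Lambda>0.
\end{equation}
The right-hand side is the Weyl term, so the constant cannot be lowered. By \cite{AL}, the validity of \eqref{eq:bly} for all $\Lambda$ passes from one value of $\gamma$ to all larger ones.

Let us first review the case without a magnetic field. Here \eqref{eq:bly} is due to Berezin \cite{B} and Li and Yau \cite{LY} for $\gamma\geq1$, while for $\gamma=0$ it is P\'olya's conjecture. P\'olya \cite{P} verified the conjecture for tiling domains, and a recent preprint of Tang and Wang \cite{TW} proves it for bounded simply connected planar domains. Frank and Larson \cite{FLa} obtained \eqref{eq:bly} for some $\gamma<1$ on convex domains, in any dimension. Speciel \cite{Sp} combined commutator sum rules with a trace identity to derive, for bounded planar open sets, the Li-Yau inequality and two thirds of P\'olya's bound.

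For an arbitrary vector potential, \eqref{eq:bly} holds for $\gamma\geq\frac32$ by the work of Laptev and Weidl \cite{LW}; see \cite{F} for bounds with an excess factor at smaller $\gamma$. For a homogeneous field it holds for $\gamma\geq1$ \cite{ELV} and \emph{fails for every $\gamma<1$} \cite{FLW}. The operator \eqref{eq:ab} was studied by Frank and Hansson \cite{FH}. Their main theorem is \eqref{eq:bly} for $\gamma\geq1$, with the right-hand side multiplied by a factor $R_\gamma(\alpha)>1$; numerically, $R_1(\frac12)\approx1.0224$. They conjectured that this factor can be removed, and their experiments suggested that \eqref{eq:bly} is true even for $\gamma=0$. The latter has since been confirmed for discs \cite{FLPS} and annuli \cite{Li} centered at the pole.

Our main result, Theorem \ref{main}, is that
\begin{equation*}
\text{\emph{\eqref{eq:bly} holds for every $\Omega$, $\alpha$ and $\Lambda$ whenever $\gamma\geq\tfrac{19}{20}$.}}
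\end{equation*}
Thus the excess factor is removed, and the range of $\gamma$ extends below the value at which it ends for a homogeneous field. The proof only requires the vector potential to be curl-free in $\Omega$. It therefore allows any number of poles and arbitrary fluxes through the holes of $\Omega$. In the same generality we strengthen the case $\gamma=1$ in a second direction, by proving that the eigenvalues satisfy
\begin{equation}\label{eq:cubes}
\sum_{j=1}^n\lambda_j^q\geq\frac n{q+1}\left(\frac{4\pi n}{|\Omega|}\right)^q,\qquad 0<q\leq3,\quad n\geq1,
\end{equation}
see Theorem \ref{cubic}. This is the Li-Yau inequality if $q=1$, and P\'olya's inequality would result from $q\to\infty$. We have not found \eqref{eq:cubes} with $q>1$ in the literature, even for the Laplacian. Finally, Theorem \ref{simply} gives \eqref{eq:bly} for \emph{every} $\gamma>0$ if $H=H_\alpha^\Omega$, $\Omega$ is bounded and simply connected and $\Lambda|\Omega|$ exceeds a constant depending only on $\gamma$. This is the only place where \cite{TW} is used.

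We do not prove \eqref{eq:bly} for $H_\alpha^\Omega$ with $\gamma=0$, a statement which for general $\Omega$ contains P\'olya's conjecture. Nor do we claim that the number $\frac{19}{20}$ is optimal.

The argument of \cite{FH} compares $H_\alpha^\Omega$ with the operator in the whole plane, and it is shown there that this comparison necessarily loses the factor $R_\gamma(\alpha)$. We work in $\Omega$ instead. In Section \ref{sec:rules} we carry the sum rules and the trace bound of \cite{Sp} over to curl-free potentials. This already settles $\gamma=1$, and it yields an exact formula for the counting function from which \eqref{eq:cubes} follows. For $\gamma<1$ the formula contains terms of the wrong sign, which come from pairs of close eigenvalues on opposite sides of $\Lambda$. The main work, done in Section \ref{sec:pairs}, is to show that these pairs account for only a small part of the remainder at $\gamma=1$. Its ingredients are a boundary form that makes sense for arbitrary open sets, a multiplier estimate in the manner of Morawetz \cite{M} and Perthame and Vega \cite{PV}, and finite propagation speed.

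\section{The Aharonov-Bohm operator in a domain}\label{sec:rules}

\subsection{Curl-free potentials}

Let $\Omega\subset\R^2$ be open and of finite area, and assume that
\begin{equation}\label{eq:flat}
\A\in C^1(\Omega,\R^2),\qquad\partial_1A_2=\partial_2A_1\quad\text{in }\Omega.
\end{equation}
Put $p_l:=-i\partial_l-A_l$. We denote by $H$ the operator associated with the closure of the form $\|p_1u\|^2+\|p_2u\|^2$ on $C_0^\infty(\Omega)$, and by $\cQ$ its form domain. Aharonov-Bohm operators are obtained by deleting the poles from $\Omega$, which does not change the area. Inner products are antilinear in the first argument.

We use two standard facts. The first is the diamagnetic inequality (see, e.g., \cite{HS}), which gives
\begin{equation}\label{eq:heat}
|e^{-sH}(x,x')|\leq\frac{e^{-|x-x'|^2/4s}}{4\pi s},\qquad
\tr e^{-sH}\leq\frac{c_\Omega}s,\qquad c_\Omega:=\frac{|\Omega|}{4\pi}.
\end{equation}
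In particular, $H$ has an orthonormal basis of eigenfunctions $u_j$ with eigenvalues $0<\lambda_1\leq\lambda_2\leq\dots$. The second, a consequence of \eqref{eq:heat} by \cite{Si}, is \emph{finite propagation speed}: $\cos(t\sqrt H)u$ is supported within distance $|t|$ of the support of $u$.

By the min-max principle, the eigenvalues in $\Omega\cap\{|x|<R\}$ converge to those in $\Omega$ as $R\to\infty$. Hence \emph{in all proofs we may and shall assume that $\Omega$ is bounded}. Since \eqref{eq:flat} is preserved under dilations, we may also take $\Lambda=1$.

The curl condition enters through the operators $D_\pm:=p_1\pm ip_2$. Integration by parts on $C_0^\infty(\Omega)$ and closure show that
\begin{equation}\label{eq:dpm}
\|D_+u\|^2=\|D_-u\|^2=\|p_1u\|^2+\|p_2u\|^2,\qquad u\in\cQ.
\end{equation}

\subsection{Sum rules}

We define
\begin{equation*}
\sigma_{jk}:=\sum_{l=1,2}|\langle u_j,p_lu_k\rangle|^2=\frac12\sum_\pm|\langle u_j,D_\pm u_k\rangle|^2=\sigma_{kj}.
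\end{equation*}
The two identities in the next lemma are well known, see \cite{HaS}. For $\A=0$ the inequality, as well as the first claim of Proposition \ref{counting}, is in \cite{Sp}.

\begin{lemma}\label{rules}
One has $\sigma_{jk}=0$ if $\lambda_j=\lambda_k$. Omitting such terms, one has for every $j$
\begin{equation*}
\sum_k\sigma_{jk}=\lambda_j,\qquad
\sum_k\frac{\sigma_{jk}}{\lambda_k-\lambda_j}=\frac12,\qquad
\beta_j:=1-\sum_k\frac{\sigma_{jk}}{\lambda_k}\geq0.
\end{equation*}
\end{lemma}

\begin{proof}
Multiplication by $x_l$ preserves $\cQ$, and $x_lp_m-p_mx_l=i\delta_{lm}$ there. Testing the equations for $u_j$ and $u_k$ with $x_lu_k$ and $x_lu_j$ gives
\begin{equation*}
(\lambda_j-\lambda_k)\langle u_j,x_lu_k\rangle=-2i\langle u_j,p_lu_k\rangle,
\end{equation*}
which proves the first claim. The first identity is Parseval's. For the second we expand $\langle x_lu_j,p_lu_j\rangle-\langle p_lu_j,x_lu_j\rangle=i$ in the basis $(u_k)$. This yields $4\sum_k|\langle u_j,p_lu_k\rangle|^2/(\lambda_k-\lambda_j)=1$, and we sum over $l$. Finally, by \eqref{eq:dpm} each of the two systems $(\lambda_k^{-1/2}D_\pm u_k)_k$ is orthonormal, so $\beta_j\geq0$ by Bessel's inequality.
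\end{proof}

It is convenient to collect these numbers in a measure on $\{(a,b):0<a<b\}$,
\begin{equation*}
\omega:=\sum_{\lambda_j<\lambda_k}\frac{\sigma_{jk}}{\lambda_j\lambda_k}\,\delta_{(\lambda_j,\lambda_k)},
\end{equation*}
and to write $\cI_t:=\{(a,b):a<t\leq b\}$. By Lemma \ref{rules}, each of $1$, $\beta_j$ and $\beta_j/\lambda_j$ equals $\sum_k\sigma_{jk}(\lambda_j\lambda_k)^{-1}K(\lambda_j,\lambda_k)$, where $K(a,b)$ is, respectively,
\begin{equation*}
\frac{2ab}{b-a},\qquad b-a,\qquad\frac{a+b}{b-a}.
\end{equation*}
These kernels are antisymmetric. Hence, for any bounded function $h$ of bounded support,
\begin{equation}\label{eq:beta}
\sum_jh(\lambda_j)\beta_j=\int(b-a)\bigl(h(a)-h(b)\bigr)\,d\omega,
\end{equation}
and in the same way
\begin{equation}\label{eq:flux}
N(t):=\#\{j:\lambda_j<t\}=\int_{\cI_t}\frac{2ab}{b-a}\,d\omega,\qquad
\sum_{\lambda_j<t}\frac{\beta_j}{\lambda_j}=\int_{\cI_t}\frac{a+b}{b-a}\,d\omega.
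\end{equation}
Only finitely many values of $a$ occur here, so all sums converge absolutely.

\subsection{The counting function}

Let
\begin{equation*}
Z(t):=c_\Omega t-N(t),\qquad
\tau(t):=c_\Omega-\sum_{\lambda_j<t}\frac{\beta_j}{\lambda_j},\qquad
\ell_{a,b}(t):=\frac{(a+b)t-2ab}{b-a}.
\end{equation*}

\begin{proposition}\label{counting}
One has $\sum_j\beta_j/\lambda_j\leq c_\Omega$, so that $\tau(t)\geq\sum_{\lambda_j\geq t}\beta_j/\lambda_j\geq0$. Moreover,
\begin{equation}\label{eq:Z}
Z(t)=t\,\tau(t)+\int_{\cI_t}\ell_{a,b}(t)\,d\omega,\qquad t>0.
\end{equation}
\end{proposition}

\begin{proof}
Formula \eqref{eq:Z} is a restatement of \eqref{eq:flux}. For $s>0$ the function $e^{-st}$ decreases, and therefore
\begin{equation*}
\frac{a+b}{b-a}\int_a^bte^{-st}\,dt\leq\frac{(a+b)^2}{2(b-a)}\int_a^be^{-st}\,dt
=\left(\frac{2ab}{b-a}+\frac{b-a}2\right)\int_a^be^{-st}\,dt.
\end{equation*}
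We integrate with respect to $\omega$ and use Tonelli's theorem, \eqref{eq:beta} and \eqref{eq:flux}. The result is
\begin{equation*}
\sum_je^{-s\lambda_j}\left(\frac{\beta_j}s+\frac{\beta_j}{s^2\lambda_j}\right)\leq\frac1s\sum_je^{-s\lambda_j}\left(1+\frac{\beta_j}2\right).
\end{equation*}
Thus $\sum_je^{-s\lambda_j}\beta_j/\lambda_j\leq s\tr e^{-sH}\leq c_\Omega$, and we let $s\to0$.
\end{proof}

The quantity against which everything will be measured is the remainder in \eqref{eq:bly} for $\gamma=\Lambda=1$,
\begin{equation*}
\cE:=\frac{c_\Omega}2-\tr(H-1)_-=\int_0^1Z(t)\,dt.
\end{equation*}

\begin{corollary}\label{moments}
With $g(a,b):=\dfrac{a(b-1)^2+b(1-a)^2}{2(b-a)}$ one has
\begin{equation}\label{eq:E}
\cE=\frac{\tau(1)}2+\int_{\cI_1}g\,d\omega.
\end{equation}
Furthermore,
\begin{multline}\label{eq:E3}
12\int_0^1t^2Z(t)\,dt=3\tau(1)+\int_{\{b<1\}}ab(b-a)^2\,d\omega\\
+\int_{\cI_1}\frac{3a(ab-1)^2+b(1-a)^3(3+a)}{b-a}\,d\omega.
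\end{multline}
In particular, both expressions are non-negative.
\end{corollary}

\begin{proof}
For $t<1$ we have $\tau(t)=\tau(1)+\sum_{t\leq\lambda_j<1}\beta_j/\lambda_j$. Hence, for $q\geq1$,
\begin{equation*}
(q+1)\int_0^1t^q\tau(t)\,dt=\tau(1)+\sum_{\lambda_j<1}\lambda_j^q\beta_j.
\end{equation*}
Rewriting the sum by \eqref{eq:beta} and inserting it into \eqref{eq:Z}, we find
\begin{equation*}
\int_0^1t^{q-1}Z(t)\,dt=\frac{\tau(1)}{q+1}+\int_{\{b<1\}}k_q\,d\omega+\int_{\cI_1}g_q\,d\omega,
\end{equation*}
where
\begin{equation*}
k_q=\int_a^bt^{q-1}\ell_{a,b}\,dt-\frac{(b-a)(b^q-a^q)}{q+1},\qquad
g_q=\int_a^1t^{q-1}\ell_{a,b}\,dt+\frac{(b-a)a^q}{q+1}.
\end{equation*}
Evaluating the integrals gives $k_1=0$, $g_1=g$, $12k_3=ab(b-a)^2$ and
\begin{equation*}
12(b-a)g_3=3(a+b)-8ab-a^4b+3a^3b^2=3a(ab-1)^2+b(1-a)^3(3+a).\qedhere
\end{equation*}
\end{proof}

We apply the Cauchy-Schwarz inequality to the two decompositions
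$b-a=(b-1)+(1-a)=a(b-1)+b(1-a)$ and obtain
\begin{equation}\label{eq:g}
g(a,b)\geq\frac{\max\{1,ab\}\,(b-a)}{2(a+b)}.
\end{equation}

\section{Close pairs of eigenvalues}\label{sec:pairs}

\subsection{The main estimate}

On $\cI_1$ we consider the measure
\begin{equation*}
d\mu:=\frac{ab(b-a)}{2(a+b)}\,d\omega.
\end{equation*}
By \eqref{eq:E} and \eqref{eq:g} its total mass is at most $\cE$. Only a small part of this amount can sit on close pairs.

\begin{proposition}\label{pairs}
For $0<y\leq\frac1{400}$,
\begin{equation}\label{eq:pairslog}
\mu\{b-a\leq y\}\leq660\,y\left(1+\log\frac1{320y}\right)\cE.
\end{equation}
Consequently, for all $y>0$,
\begin{equation}\label{eq:pairs}
\mu\{b-a\leq y\}\leq\min\{1,50\sqrt y\}\,\cE.
\end{equation}
\end{proposition}

The second bound follows from the first because $1+\log x\leq2\sqrt{x/e}$, and because it is trivial for $y\geq\frac1{2500}$. The proof of \eqref{eq:pairslog} is given in Subsection \ref{sec:proof}, after some preparation.

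\subsection{A boundary form}

For smooth $\partial\Omega$ the commutator $[H,D_+]$ is given by a boundary integral of normal derivatives. We need a substitute for rough sets. Let $\mathcal B_\pm$ be the Hilbert space of those $f\in L_2(\Omega)$ for which the distribution $D_\pm f$ lies in $L_2(\Omega)$, with $\|f\|_\pm^2:=\|f\|^2+\|D_\pm f\|^2$. By \eqref{eq:dpm}, $\cQ$ is a closed subspace of both spaces. We put
\begin{equation*}
|f|_\pm:=\inf_{v\in\cQ}\|f-v\|_\pm.
\end{equation*}
The form
\begin{equation*}
\Gamma(f_+,f_-):=\langle D_+f_+,f_-\rangle-\langle f_+,D_-f_-\rangle,\qquad f_\pm\in\mathcal B_\pm,
\end{equation*}
is bounded by $\|f_+\|_+\|f_-\|_-$ and vanishes if one of its arguments belongs to $\cQ$. Therefore
\begin{equation}\label{eq:green}
|\Gamma(f_+,f_-)|\leq|f_+|_+\,|f_-|_-.
\end{equation}
If $u\in\dom H$, then polarization of \eqref{eq:dpm} shows that $D_\mp u\in\mathcal B_\pm$ and $D_\pm D_\mp u=Hu$. In particular,
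\begin{equation}\label{eq:force}
\Gamma(D_-u_j,D_+u_k)=(\lambda_j-\lambda_k)\langle u_j,D_+u_k\rangle.
\end{equation}
Our \emph{boundary form} is the non-negative quadratic form
\begin{equation*}
\fb[u]:=\tfrac12\bigl(|D_-u|_+^2+|D_+u|_-^2\bigr),\qquad u\in\dom H.
\end{equation*}
The next two lemmas say that it is controlled by $\cE$ and that it is almost local.

\begin{lemma}\label{size}
For all $t>0$,
\begin{equation}\label{eq:w}
w(t):=\sum_{\lambda_j<t}\frac{\fb[u_j]}{(1+\lambda_j)^2}\leq2(1+t)\,\cE.
\end{equation}
Moreover, with $\phi(k^2):=(k^{-1}\sin k)^4$,
\begin{equation}\label{eq:nine}
\sum_j\phi(\lambda_j)^2\,\fb[u_j]\leq9\,\cE.
\end{equation}
\end{lemma}

\begin{proof}
The functions $(1+\lambda_k)^{-1/2}u_k$ form an orthonormal basis of $\cQ\subset\mathcal B_\pm$. We have $\|D_\mp u_j\|_\pm^2=\lambda_j(1+\lambda_j)$ and $\langle u_k,D_\mp u_j\rangle_\pm=(1+\lambda_j)\langle u_k,D_\mp u_j\rangle$. Hence
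\begin{equation*}
\frac{\fb[u_j]}{(1+\lambda_j)^2}=\sum_k\sigma_{jk}\left(\frac1{1+\lambda_j}-\frac1{1+\lambda_k}\right),\qquad
w(t)=\int_{\cI_t}\frac{ab(b-a)}{(1+a)(1+b)}\,d\omega.
\end{equation*}
By \eqref{eq:g} the last integrand is at most $2g$ on $\cI_1$. Since $w$ is non-decreasing, this proves \eqref{eq:w} for $t\leq1$. For $t>1$ we use the same bound where $a<1$, and the bound $b-a$ where $a\geq1$. Formula \eqref{eq:beta}, with $h$ the characteristic function of $[1,t)$, gives
\begin{align*}
\int_{\{1\leq a<t\leq b\}}(b-a)\,d\omega
&=\sum_{1\leq\lambda_j<t}\beta_j+\int_{\{a<1\leq b<t\}}(b-a)\,d\omega\\
&\leq t\,\tau(1)+2(1+t)\int_{\{a<1\leq b<t\}}g\,d\omega,
\end{align*}
by Proposition \ref{counting} and \eqref{eq:g}. Adding the two contributions and using \eqref{eq:E}, we obtain \eqref{eq:w}.

Next, $k^{-2}\sin^2k\leq3/(3+k^2)$. For $k^2\geq\frac32$ this follows from $\sin^2k\leq1$, and for smaller $k$ from $\sin^{-2}k\geq k^{-2}+\frac13$. It implies $(1+t)\phi(t)\leq\frac98$, so that
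\begin{equation*}
(1+t)^2\phi(t)^2\leq\Psi(t):=\min\bigl\{(\tfrac98)^2,\ (1+t)^2t^{-4}\bigr\}.
\end{equation*}
As $\Psi$ is non-increasing, the sum in \eqref{eq:nine} is at most
\begin{equation*}
\int_0^\infty w\,|\Psi'|\,dt\leq2\cE\left(\Psi(0)+\int_0^\infty\Psi\,dt\right)
\leq2\cE\left(\frac52\cdot\frac{81}{64}+\frac23+\frac49+\frac8{81}\right)\leq9\cE,
\end{equation*}
where we have split the integral at $t=\frac32$.
\end{proof}

Let $\chi(x):=\cos(\pi x_1/8)\cos(\pi x_2/8)$ on $[-4,4]^2$ and $\chi:=0$ elsewhere, and put $\chi_\nu:=\chi(\cdot-\nu)$ for $\nu\in4\Z^2$. Then $\sum_\nu\chi_\nu^2=1$, $\sum_\nu\chi_\nu\nabla\chi_\nu=0$ and $\sum_\nu|\nabla\chi_\nu|^2=\kappa:=\pi^2/32$ almost everywhere. We define
\begin{equation*}
\fb_\nu[u]:=\tfrac12\bigl(|\chi_\nu D_-u|_+^2+|\chi_\nu D_+u|_-^2\bigr).
\end{equation*}

\begin{lemma}\label{local}
For $u\in\dom H$ one has $(1+\kappa)^{-1}\fb[u]\leq\sum_\nu\fb_\nu[u]\leq(1+\kappa)\fb[u]$.
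\end{lemma}

\begin{proof}
Multiplication by a bounded Lipschitz function preserves $\cQ$ and $\mathcal B_\pm$. The identities for $\chi_\nu$ give
\begin{equation*}
\sum_\nu\|\chi_\nu f\|_\pm^2=\|f\|_\pm^2+\kappa\|f\|^2.
\end{equation*}
Applying this to $f-v$ with $v\in\cQ$, we get $\sum_\nu|\chi_\nu f|_\pm^2\leq(1+\kappa)|f|_\pm^2$.

Conversely, let $f_\nu\in\mathcal B_\pm$ and $f:=\sum_\nu\chi_\nu f_\nu$. At each point, the component $F^\perp$ of the vector $(f_\nu)$ orthogonal to the unit vector $(\chi_\nu)$ satisfies $|f|^2+|F^\perp|^2=\sum_\nu|f_\nu|^2$. Since $\sum_\nu\chi_\nu\nabla\chi_\nu=0$,
\begin{equation*}
|D_\pm f|^2\leq\Bigl(\bigl(\textstyle\sum_\nu|D_\pm f_\nu|^2\bigr)^{1/2}+\sqrt\kappa\,|F^\perp|\Bigr)^2
\leq(1+\kappa)\Bigl(\textstyle\sum_\nu|D_\pm f_\nu|^2+|F^\perp|^2\Bigr).
\end{equation*}
Thus $\|f\|_\pm^2\leq(1+\kappa)\sum_\nu\|f_\nu\|_\pm^2$. The choice $f_\nu=\chi_\nu D_\mp u-v_\nu$ with arbitrary $v_\nu\in\cQ$ gives the lower bound.
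\end{proof}

\subsection{A multiplier estimate}

For the rest of this section we fix $0<y\leq\frac1{400}$ and denote by $E$ the spectral projection of $H$ for the interval $[1-y,1+y]$. A function in $\ran E$ can concentrate in a disc of fixed size only if its boundary form is large.

\begin{lemma}\label{morawetz}
For every $u\in\ran E$ and every disc $B\subset\R^2$ of radius $10$,
\begin{equation*}
\int_{B\cap\Omega}|u|^2\,dx\leq14\,\fb[u]+27\,y\|u\|^2.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\|u\|=1$, let $z$ be the complex coordinate centered at the center of $B$, and put
\begin{equation*}
\varrho:=(196+|z|^2)^{1/2},\qquad X:=\frac z\varrho,\qquad c:=\frac{|z|^2}{2\varrho^3}.
\end{equation*}
Then $|X|\leq1$, $\partial_zX=\varrho^{-1}-c$ and $|\partial_{\bar z}X|=c\leq(42\sqrt3)^{-1}<0.014$. We write $f_\pm:=D_\mp u$, so that $\|f_\pm\|\leq\sqrt{1+y}$. The commutators of $D_+$ and $D_-$ with $X$ are $-2i\partial_{\bar z}X$ and $-2i\partial_zX$. It follows that $|Xf_+|_+\leq1.028\,|f_+|_+$, and by \eqref{eq:green}
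\begin{equation*}
|\Gamma(Xf_+,f_-)|\leq1.028\,\fb[u].
\end{equation*}
On the other hand,
\begin{equation*}
\Gamma(Xf_+,f_-)=\langle XHu,f_-\rangle-\langle Xf_+,Hu\rangle+\langle-2i(\partial_{\bar z}X)f_+,f_-\rangle.
\end{equation*}
Replacing $Hu$ by $u$ causes an error of at most $2y\sqrt{1+y}$, and since $Xu\in\cQ$,
\begin{equation*}
\langle Xu,D_+u\rangle-\langle XD_-u,u\rangle=\langle-2i(\partial_zX)u,u\rangle.
\end{equation*}
We conclude that
\begin{equation*}
\int(\varrho^{-1}-c)|u|^2\,dx\leq\int c\,|f_+||f_-|\,dx+0.514\,\fb[u]+y\sqrt{1+y}.
\end{equation*}
Now $|f_+||f_-|\leq|p_1u|^2+|p_2u|^2$, and
\begin{align*}
\int c\,(|p_1u|^2+|p_2u|^2)\,dx&=\operatorname{Re}\langle cu,Hu\rangle+\frac12\int(\Delta c)|u|^2\,dx\\
&\leq\int\bigl(c+\tfrac12\Delta c\bigr)|u|^2\,dx+0.014\,y.
\end{align*}
With $s:=196\varrho^{-2}\in(0,1]$ one computes $\Delta c=\frac12\varrho^{-3}(1-12s+15s^2)\leq2\varrho^{-3}$. Also $\varrho^{-1}-2c=196\varrho^{-3}$. Altogether,
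\begin{equation*}
195\int\varrho^{-3}|u|^2\,dx\leq0.514\,\fb[u]+1.016\,y.
\end{equation*}
On $B$ we have $\varrho^3/195\leq296^{3/2}/195<26.2$, which gives the assertion.
\end{proof}

\subsection{Proof of Proposition \ref{pairs}}\label{sec:proof}

Let $s_i\geq0$ be the eigenvalues of the form $\fb$ on the finite-dimensional space $\ran E\subset L_2(\Omega)$. For $\epsilon>0$, let $\cS_\epsilon$ be the span of the eigenvectors with $s_i\leq\epsilon$, and put $\Sigma(\epsilon):=\sum_{s_i\leq\epsilon}s_i$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:Sigma}
\Sigma(\epsilon)\leq1300\min\{\epsilon,\tfrac1{80}\}\,\cE,\qquad\epsilon\geq4y.
\end{equation}
By \eqref{eq:w}, $\sum_is_i\leq2(2+y)^3\cE\leq\frac{1300}{80}\cE$. It remains to prove the bound that is linear in $\epsilon$.

Let $T_\nu\geq0$ be the bounded operator in $L_2(\Omega)$ with quadratic form $\fb_\nu[\phi(H)\,\cdot\,]$. By Lemma \ref{local} and \eqref{eq:nine},
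\begin{equation*}
\sum_\nu\tr T_\nu\leq9(1+\kappa)\cE.
\end{equation*}
The Fourier transform of $k\mapsto\phi(k^2)$ is supported in $[-4,4]$, so $\phi(H)$ enlarges supports by at most $4$. The support of $\chi_\nu$ lies within distance $4\sqrt2<6$ of $\nu$. Hence $T_\nu=1_\nu T_\nu1_\nu$, where $1_\nu$ is the characteristic function of the disc of radius $10$ about $\nu$.

We have $\phi(1)=\sin^41>\frac12$ and $|(\log\phi)'|\leq0.72$ on $[1-y,1+y]$, so that $|\phi(1)/\phi-1|\leq y$ on this interval. For a normalized $u\in\cS_\epsilon$, Lemma \ref{morawetz} and the bounds $y\leq\epsilon/4$, $y\leq\sqrt\epsilon/40$ therefore give
\begin{equation*}
\|1_\nu\phi(H)^{-1}u\|^2\leq4\bigl(\|1_\nu u\|+y\bigr)^2\leq4\bigl(\sqrt{20.75}+\tfrac1{40}\bigr)^2\epsilon\leq84\,\epsilon.
\end{equation*}
Here the inverse is taken on $\ran E$. In other words, the restriction $V_\nu$ of $1_\nu\phi(H)^{-1}$ to $\cS_\epsilon$ satisfies $\|V_\nu\|^2\leq84\epsilon$. Since $\fb_\nu[u]=\langle V_\nu u,T_\nu V_\nu u\rangle$ on $\cS_\epsilon$, a second application of Lemma \ref{local} yields
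\begin{equation*}
\Sigma(\epsilon)\leq(1+\kappa)\sum_\nu\tr V_\nu^*T_\nu V_\nu\leq84\cdot9\,(1+\kappa)^2\,\epsilon\,\cE\leq1300\,\epsilon\,\cE.
\end{equation*}

\emph{Step 2.} Let $\cF:=[H,ED_+E]$, acting in $\ran E$, and fix $\epsilon:=4.01y<\frac1{80}$. We estimate the trace norm of $\cF$. Since $\cF=[H-1,ED_+E]$, its operator norm is at most $2y\sqrt{1+y}\leq\epsilon/2$. By \eqref{eq:force} and \eqref{eq:green},
\begin{equation*}
|\langle u,\cF v\rangle|\leq\tfrac12|D_-u|_+^2+\tfrac12|D_+v|_-^2,\qquad u,v\in\ran E.
\end{equation*}
Let $\Pi$ be the projection onto $\cS_\epsilon$. Summing over two orthonormal bases of $\cS_\epsilon$ formed by the singular vectors of $\Pi\cF\Pi$, we find $\|\Pi\cF\Pi\|_1\leq\Sigma(\epsilon)$. The rank of $\cF-\Pi\cF\Pi$ is at most $2n$, where $n:=\#\{i:s_i>\epsilon\}$. Thus the $(m+2n)$-th singular value of $\cF$ does not exceed the $m$-th one of $\Pi\cF\Pi$, and
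\begin{equation*}
\|\cF\|_1\leq\Sigma(\epsilon)+2n\|\cF\|\leq\sum_i\min\{s_i,\epsilon\}=\epsilon\int_\epsilon^\infty\Sigma(s)\,\frac{ds}{s^2}.
\end{equation*}
By \eqref{eq:Sigma},
\begin{equation}\label{eq:F}
\|\cF\|_1\leq1300\,\epsilon\left(1+\log\frac1{80\epsilon}\right)\cE.
\end{equation}

\emph{Step 3.} Write $E=E_-+E_+$, corresponding to the intervals $[1-y,1)$ and $[1,1+y]$. The operator $C:=E_+D_+E_--E_-D_+E_+$ has norm at most $\sqrt{1+y}$. Since $|\langle u_j,D_+u_k\rangle|^2+|\langle u_k,D_+u_j\rangle|^2=2\sigma_{jk}$,
\begin{equation*}
\tr C^*\cF=2\sum_{1-y\leq\lambda_j<1\leq\lambda_k\leq1+y}(\lambda_k-\lambda_j)\,\sigma_{jk}.
\end{equation*}
Every pair $(a,b)\in\cI_1$ with $b-a\leq y$ lies in the range of this sum and has $a+b\geq2-y$. Therefore
\begin{equation*}
\mu\{b-a\leq y\}\leq\frac{\sqrt{1+y}}{4(2-y)}\,\|\cF\|_1\leq0.126\,\|\cF\|_1.
\end{equation*}
Together with \eqref{eq:F} and $0.126\cdot1300\cdot4.01<660$, this proves \eqref{eq:pairslog}.\qed

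\section{Magnetic Berezin-Li-Yau inequalities}\label{sec:bly}

\subsection{Moments of order less than one}

We are now ready for the main result.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be an open set of finite area, let $\A$ satisfy \eqref{eq:flat}, and let $H$ be the Dirichlet realization of $(\D-\A)^2$ in $\Omega$. Then for all $\gamma\geq\frac{19}{20}$ and $\Lambda>0$,
\begin{equation*}
\tr(H-\Lambda)_-^\gamma\leq\frac1{4\pi(\gamma+1)}|\Omega|\Lambda^{\gamma+1}.
\end{equation*}
In particular, this holds for $H=H_\alpha^\Omega$ with any $\alpha\in\R$.
\end{theorem}

\begin{proof}
By \cite{AL} and scaling it suffices to consider $\Lambda=1$ and $\gamma=1-\delta$ with $\delta=\frac1{20}$. From $(1-t)^{-\delta}=1+\int_{1-t}^1\delta h^{-1-\delta}\,dh$ we obtain
\begin{equation}\label{eq:split}
\begin{split}
\frac1\gamma\left(\frac{c_\Omega}{\gamma+1}-\tr(H-1)_-^\gamma\right)&=\int_0^1(1-t)^{-\delta}Z(t)\,dt\\
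&=\cE+\int_0^1\delta h^{-1-\delta}\int_{1-h}^1Z(t)\,dt\,dh.
\end{split}
\end{equation}
We bound the inner integral from below by means of \eqref{eq:Z}, dropping the term $t\tau(t)\geq0$. A pair $(a,b)$ then contributes the integral of $\ell_{a,b}$ over $(a,b)\cap(1-h,1)$. On $[a,b]$ the affine function $\ell_{a,b}$ increases from $-a$ to $b$. If $b<1$, we integrate it over a final segment of $(a,b)$, and the contribution is non-negative. If $(a,b)\in\cI_1$, the contribution is bounded below both by $-ah$ and by $-\int_a^b(\ell_{a,b})_-\,dt$. Moreover,
\begin{equation*}
\min\left\{ah,\int_a^b(\ell_{a,b})_-\,dt\right\}=\min\left\{ah,\frac{a^2(b-a)}{2(a+b)}\right\}
\leq\frac{ab(b-a)}{2(a+b)}\min\left\{\frac{4h}{b-a},1\right\}.
\end{equation*}
Hence
\begin{equation}\label{eq:loss}
-\int_{1-h}^1Z(t)\,dt\leq\int_{\cI_1}\min\left\{\frac{4h}{b-a},1\right\}d\mu=\int_0^1\mu\{b-a<4h/s\}\,ds.
\end{equation}
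By \eqref{eq:pairs}, the right-hand side is at most $(200\sqrt h-10^4h)\,\cE$ for $h\leq10^{-4}$, and at most $\cE$ for all $h$. Consequently \eqref{eq:split} is not less than
\begin{equation*}
\cE-\left[10^{4\delta}\left(1+\frac{4\delta}{1-2\delta}-\frac\delta{1-\delta}\right)-1\right]\cE
=\left(2-\frac{10^{4\delta}}{(1-\delta)(1-2\delta)}\right)\cE.
\end{equation*}
For $\delta=\frac1{20}$ the fraction equals $10^{1/5}/0.855<1.86$. Since $\cE\geq0$, the theorem follows.
\end{proof}

\begin{remark}
If \eqref{eq:pairslog} is used in \eqref{eq:loss} in place of \eqref{eq:pairs}, the integral over $h$ converges for all $\delta<1$. Thus for every $0<\gamma<1$ there is a constant $C_\gamma$, independent of the bounded set $\Omega$ and of $\A$, with
\begin{equation*}
\tr(H-1)_-^\gamma\leq\frac{c_\Omega}{\gamma+1}+C_\gamma\,\cE.
\end{equation*}
What restricts $\gamma$ in Theorem \ref{main} is therefore the size of the constant in \eqref{eq:pairslog}, and not the dependence on $y$.
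\end{remark}

\subsection{Powers of the eigenvalues}

The second improvement relies only on Section \ref{sec:rules}.

\begin{theorem}\label{cubic}
Let $\Omega$, $\A$ and $H$ be as in Theorem \ref{main}, and let $0<q\leq3$. Then for all $\Lambda>0$ and $n\geq1$,
\begin{equation*}
\tr(H^q-\Lambda^q)_-\leq\frac q{4\pi(q+1)}|\Omega|\Lambda^{q+1},\qquad
\sum_{j=1}^n\lambda_j^q\geq\frac n{q+1}\left(\frac{4\pi n}{|\Omega|}\right)^q.
\end{equation*}
\end{theorem}

\begin{proof}
By \eqref{eq:E3} and scaling, $\int_0^st^2Z(t)\,dt\geq0$ for every $s>0$. Therefore
\begin{equation*}
\int_0^\Lambda t^{q-1}Z\,dt=\Lambda^{q-3}\int_0^\Lambda t^2Z\,dt+(3-q)\int_0^\Lambda s^{q-4}\int_0^st^2Z\,dt\,ds\geq0.
\end{equation*}
This is the first inequality, because $\tr(H^q-\Lambda^q)_-=q\int_0^\Lambda t^{q-1}N(t)\,dt$. The second follows from $\sum_{j\leq n}\lambda_j^q\geq n\Lambda^q-\tr(H^q-\Lambda^q)_-$ with $\Lambda=n/c_\Omega$.
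\end{proof}

\begin{remark}
The constants in both theorems are optimal by Weyl's law. The condition that $\A$ be curl-free cannot be dropped from either of them. For Theorem \ref{main} this is shown in \cite{FLW}. For Theorem \ref{cubic}, recall that in a homogeneous field of strength $B$ a large square has asymptotically $B|\Omega|/2\pi$ eigenvalues close to $B$. The inequality would then force $2^q\leq q+1$, that is, $q\leq1$.
\end{remark}

\section{Simply connected domains}\label{sec:simply}

\subsection{Moments of arbitrary positive order}

We return to the operator \eqref{eq:ab} with a single pole.

\begin{theorem}\label{simply}
For every $\gamma>0$ there is a constant $W_\gamma$ with the following property. If $\Omega\subset\R^2$ is a bounded simply connected domain, $\alpha\in\R$ and $\Lambda|\Omega|\geq W_\gamma$, then
\begin{equation*}
\tr(H_\alpha^\Omega-\Lambda)_-^\gamma\leq\frac1{4\pi(\gamma+1)}|\Omega|\Lambda^{\gamma+1}.
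\end{equation*}
\end{theorem}

Note that $W_\gamma$ depends neither on the regularity of $\partial\Omega$ nor on the position of the pole. The input from \cite[Theorem 1.1]{TW} is that, for such $\Omega$, the Dirichlet Laplacian $H_0^\Omega$ has fewer than $c_\Omega t$ eigenvalues in $[0,t]$, for every $t>0$.

By Theorem \ref{main} we may assume $\gamma<1$, and we take $\Lambda=1$ and $|\Omega|\geq1$. Below, $c$ and $C$ denote positive constants depending at most on $\gamma$. Put
\begin{equation*}
d(x):=\dist(x,\Omega^c),\qquad V:=|\{x\in\Omega:d(x)<1\}|.
\end{equation*}
The theorem is a consequence of the following two estimates, since $V\geq c|\Omega|^{1/2}$ by Lemma \ref{layers} below.

\begin{proposition}\label{compare}
Under these assumptions,
\begin{gather}
\tr(H_0^\Omega-1)_-^\gamma\leq\frac{c_\Omega}{\gamma+1}-cV,\label{eq:gain}\\
\bigl|\tr(H_\alpha^\Omega-1)_-^\gamma-\tr(H_0^\Omega-1)_-^\gamma\bigr|\leq CV^{1-\gamma/8}.\label{eq:diff}
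\end{gather}
\end{proposition}

\subsection{Proof of Proposition \ref{compare}}

We shall use repeatedly that $\Omega^c$ is connected and unbounded.

\begin{lemma}\label{layers}
One has $|\Omega|\leq CV^2$, and $\int_\Omega(1+d)^{-1-\delta}\,dx\leq C_\delta V$ for every $\delta>0$.
\end{lemma}

\begin{proof}
Since $d\leq|\Omega|^{1/2}$, both claims follow by dyadic summation from
\begin{equation*}
|\{s\leq d<2s\}|\leq CsV,\qquad s\geq1.
\end{equation*}
Let $x_1,\dots,x_n$ be a maximal $s$-separated subset of $\{s\leq d<2s\}$. The area of this set is then at most $\pi s^2n$. Let $x_i'$ be a point of $\Omega^c$ nearest to $x_i$. For $d(x_i)/2<r<d(x_i)$, the circle of radius $r$ about $x_i'$ meets $\Omega^c$. It also meets the segment from $x_i'$ to $x_i$, at a point where $d=r\geq\frac12$. So it contains an arc of length $\frac12$ in $\Omega\cap\{d<1\}$. Integrating over $r$, we see that the disc of radius $4s$ about $x_i$ contains a part of $\Omega\cap\{d<1\}$ of area at least $s/4$. No point lies in more than $81$ of these discs, and so $n\leq324V/s$.
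\end{proof}

\begin{proof}[Proof of \eqref{eq:gain}]
Let $Z$ refer to $H_0^\Omega$, so that $Z\geq0$ by \cite{TW}. The Feynman-Kac formula gives
\begin{equation*}
s\int_0^\infty e^{-st}Z(t)\,dt=\frac{c_\Omega}s-\tr e^{-sH_0^\Omega}=\frac1{4\pi s}\int_\Omega P_s(x)\,dx,
\end{equation*}
where $P_s(x)$ is the probability that the Brownian bridge from $x$ to $x$ associated with $e^{s\Delta}$ leaves $\Omega$. We have $P_1\leq C(1+d)^{-2}$, and hence $\int_0^\infty e^{-t}Z\,dt\leq CV$ by Lemma \ref{layers}.

With a positive probability independent of $s$, the bridge contains a closed curve surrounding the disc of radius $\sqrt s$ about $x$. If $d(x)<\sqrt s$, such a curve meets $\Omega^c$, so $P_s(x)\geq c$. For $s\geq1$ it follows that
\begin{equation*}
cs^{-2}V\leq\int_0^\infty e^{-st}Z\,dt\leq\int_0^1Z\,dt+Ce^{1-s}V.
\end{equation*}
Fixing $s$ large, we get $\int_0^1Z\,dt\geq cV$. As $Z\geq0$, the same lower bound holds for $\int_0^1(1-t)^{\gamma-1}Z\,dt$, which is \eqref{eq:gain}.
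\end{proof}

\begin{proof}[Proof of \eqref{eq:diff}]
We use the wave equation on a scale depending on the point, an idea going back to Seeley \cite{Se}. For $x\in\Omega\setminus\{0\}$ let
\begin{equation*}
m_x^\alpha:=\sum_j|u_j(x)|^2\delta_{\sqrt{\lambda_j}},
\end{equation*}
formed with the eigenfunctions and eigenvalues of $H_\alpha^\Omega$. Let $G$ be an even Schwartz function whose Fourier transform is supported in $(-r,r)$. The potential $\A_0$ is a gradient in the disc of radius $|x|$ about $x$. Finite propagation speed and uniqueness for the wave equation therefore give
\begin{align}
\int G\,dm_x^\alpha&=\int G\,dm_x^0&&\text{if }r\leq|x|,\label{eq:gauge}\\
\int G\,dm_x^\alpha&=\frac1{2\pi}\int_0^\infty G(k)\,k\,dk&&\text{if }r\leq\min\{d(x),|x|\}.\label{eq:free}
\end{align}
Put $\rho:=\max\{1,\min\{d(x),|x|\}\}$. Then, for all real $k_0$,
\begin{equation*}
m_x^\alpha([k_0,k_0+\rho^{-1}])\leq C(1+|k_0|)^2\rho^{-1}.
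\end{equation*}
For $\rho=1$ this follows from \eqref{eq:heat}. For $\rho>1$ we apply \eqref{eq:free} to the function $G(k)=\eta(\rho(k-k_0))+\eta(\rho(-k-k_0))$, where $\eta\geq0$ is a fixed Schwartz function with $\eta\geq1$ on $[0,1]$ and Fourier transform supported in $(-1,1)$. Summing over intervals, we obtain
\begin{equation}\label{eq:window}
\int(1+\rho|k-1|)^{-4}\,dm_x^\alpha(k)\leq C\rho^{-1},
\end{equation}
and the same holds for $m_x^0$.

Now let $f(k):=(1-k^2)_+^\gamma$. Let $\zeta$ be an even Schwartz function with integral $1$ whose Fourier transform is constant near $0$ and supported in $(-1,1)$, and put $G_r:=f*r\zeta(r\,\cdot)$. Then
\begin{equation}\label{eq:approx}
|f(k)-G_r(k)|\leq Cr^{-\gamma}(1+r|k-1|)^{-4},\qquad k\geq0,\quad r\geq1.
\end{equation}
For $|k-1|\leq1/r$ this holds because $f$ is H\"older continuous of order $\gamma$. Otherwise we use that all moments of $\zeta$ of positive order vanish, and that $f(k-s)$ differs from its Taylor polynomial of degree four in $s$ by at most $C|k-1|^{\gamma-5}|s|^5$, for all $s\in\R$.

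For $|x|\geq1$ we take $r=|x|\geq\rho$ and combine \eqref{eq:gauge}, \eqref{eq:window} and \eqref{eq:approx}. For $|x|<1$ we use \eqref{eq:heat}. In either case
\begin{align*}
\left|\int f\,dm_x^\alpha-\int f\,dm_x^0\right|&\leq\frac C{(1+|x|)^\gamma\rho}\\
&\leq\frac C{(1+|x|)^{1+\gamma}}+\frac C{(1+|x|)^{\gamma/2}(1+d(x))^{1+\gamma/2}}.
\end{align*}
It remains to integrate over $\Omega$. By rearrangement and Lemma \ref{layers}, the first term contributes at most $C|\Omega|^{(1-\gamma)/2}\leq CV^{1-\gamma}$. Splitting the integral of the second term at $|x|=V^{1/4}$, we bound it by $CV^{1/2}+CV^{1-\gamma/8}$. Since $V\geq c$, this proves \eqref{eq:diff}.
\end{proof}

\end{document}
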